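\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsubsection}[runin]{\bfseries}{\thesubsubsection}{1em}{}[]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Mk}{\mathcal M_k}\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Sym}{Sym}
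\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Aut}{Aut}

\title{The monodromy conjecture for Hilbert schemes of points on a surface in arbitrary residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field with algebraically closed residue field of characteristic $p\ge0$. Let $X$ be a K3 surface, or a torsor under an abelian surface, which has a log smooth model over a tame extension of $K$. We prove the monodromy conjecture for $\Hilb^n(X)$ for all $n$ and all $p$. The conjecture is not assumed for $X$, and only the class of the affine line is inverted in the Grothendieck ring. We also show that a sum of $n$ poles of $Z_X$ need not be a pole of $Z_{\Hilb^n(X)}$.

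\begin{center}{\bfseries Excerptum}\end{center}
Coniecturam monodromiae pro omnibus schematibus Hilbertianis punctorum superficiei K3 uel abelianae probamus, quaecumque sit characteristica corporis residui, dummodo superficies post extensionem moderate ramificatam exemplar logarithmice leue habeat.
\end{abstract}

\section*{Introduction}

The motivic zeta function of a Calabi--Yau variety over a local field records how its motivic volume changes under ramified extensions. By analogy with the conjecture of Igusa, Denef and Loeser on hypersurface singularities, its poles should be visible in the monodromy.

Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p\geq0$. Both equal and mixed characteristic are allowed. Let $\sigma$ be a topological generator of the tame inertia group, and fix a prime $\ell\neq p$ and an embedding $\Q_\ell\subset\mathbb C$. For a smooth proper $K$-variety $V$ with a volume form $\omega$, put
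\[
Z_{V,\omega}(T)=\sum_{p\nmid d}\Big(\int_{V(d)}|\omega|\Big)T^d\in\Mk[[T]],
\]
where $V(d)$ is the base change to the extension of degree $d$ and $\Mk$ is the ring of \S\ref{s:ring}. We say that a series has its \emph{poles in} $\Theta\subset\Q$ if it belongs to $\Mk[T,(1-\LL^{-a}T^b)^{-1}: b>0,\ a/b\in\Theta]$.

\begin{conjecture*}[Monodromy conjecture in $\Mk$]
The poles of $Z_{V,\omega}$ lie in a set of rational numbers $\theta$ such that $e^{2\pi i\theta}$ is an eigenvalue of $\sigma$ on the tame part of $H^*(V_{\overline K},\Q_\ell)$.
\end{conjecture*}

Halle and Nicaise established this for tame abelian varieties \cite{HN11} and, when $p=0$, for varieties with an equivariant Kulikov model \cite{HN18}. Jaspers \cite{Ja} and Overkamp \cite{Ov} treated particular K3 surfaces; see \cite{LN} for further cases. Pagano \cite{Pa} showed that the conjecture passes from a surface $X$ with trivial canonical bundle to $\Hilb^n(X)$, after inverting all the classes $\LL^r-1$ or completing $\Mk$. When $p>0$, his theorem requires $n<p$, and an sncd model of $X$ with multiplicities prime to $p$.

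We remove the assumption that $X$ satisfies the conjecture, the bound on $n$, and the localisation. Our concern is chiefly with $p>0$, but the proof is uniform in $p$. The hypothesis on the model is weakened to the following one.
\begin{itemize}
\item[$(*)$] For some $d_0$ prime to $p$, the surface $X(d_0)$ has a proper model (a scheme or an algebraic space) which is log smooth for the log structure given by the special fibre.
\end{itemize}
Condition $(*)$ is automatic if $p=0$. It follows from Pagano's hypothesis, and from semistable reduction over a tame extension. It holds for every tame abelian surface \cite{BS}. We write $\Sigma^n\Theta$ for the set of sums of $n$ elements of $\Theta$.

\begin{theorem*}
Let $X$ be a K3 surface or a torsor under an abelian surface over $K$, satisfying $(*)$, with a volume form $\omega$. There is a finite set $\Theta\subset\Q$ such that:
\begin{enumerate}
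\item $e^{2\pi i\theta}$ is an eigenvalue of $\sigma$ on $H^2(X_{\overline K},\Q_\ell)$ for every $\theta\in\Theta$;
\item for every $n\ge1$, the poles of $Z_{\Hilb^n(X),\omega^{[n]}}$ lie in $\Sigma^n\Theta$.
\end{enumerate}
Consequently $\Hilb^n(X)$ satisfies the monodromy conjecture in $\Mk$ for every $n\geq 1$.
\end{theorem*}

Unless $K$ itself has characteristic $2$ or $3$, every surface with trivial canonical bundle is of one of these two kinds. We do not know whether $(*)$ can be replaced by tameness of the cohomology alone. We do not consider the refinement of the conjecture with a $\widehat\mu$-action on the coefficients.

\begin{proof}[Sketch of the proof]
For $n\ge p$, a subscheme of length $n$ may have wild residue fields. We therefore cut the whole of $X(\overline K)$ into \emph{tiles}. These are pieces with a smooth model over some $R[t^{1/M}]$, where $t$ is a uniformizer, equivariant for the group scheme $\mu_M$. Here $p$ may divide $M$. The Weil restriction method of \cite{Ed,Pa} applies to each tile, and extends Pagano's product formula to all $n$.

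The tiles come in finitely many families indexed by polytopes, whose vertices give the candidate poles. To find them we construct an equivariant minimal model which is log smooth away from rational double points. That such points should account for the additional poles was suggested by Lunardon \cite{Lu}. At each of them we consider the largest order $r$ to which all exceptional curves of a simultaneous resolution deform. The first obstruction produces a monodromy eigenvalue. A weighted rescaling by the same $r$ produces the corresponding family of tiles, together with new double points. This process terminates.
\end{proof}

Pagano also asks whether every sum of $n$ poles of $Z_X$ is a pole of $Z_{\Hilb^n(X)}$. The answer is negative (Proposition \ref{p:quartic}).

\begin{proposition*}
There is a quartic surface $X$ over $\mathbb C((t))$ such that, for every $n$, the poles of $Z_{\Hilb^n(X),\omega^{[n]}}$ are exactly the numbers $j^2/2$ with $j\in\Z$ and $j^2\le n$.
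\end{proposition*}

\subsection*{Organization of the paper}
In \S\ref{s:series} we bound the poles of symmetric powers without partial fractions. Tiles are introduced in \S\ref{s:tiles}. The minimal model is built in \S\ref{s:model}, and its double points are analysed in \S\ref{s:rdp}. The formula for Hilbert schemes is proved in \S\ref{s:hilb}, and the two results above in \S\ref{s:proof}.

\section{Formal series in the motivic ring}\label{s:series}

\subsection{The Grothendieck ring}\label{s:ring}

\subsubsection{} We denote by $\Mk$ the quotient of $K_0(\mathrm{Var}_k)[\LL^{-1}]$ which identifies the source and target of every universal homeomorphism. This changes nothing if $p=0$, and it is the usual ring for motivic integration in mixed characteristic and for symmetric powers in characteristic $p$ \cite{CNS}.

Symmetric powers extend to $\Mk$. The series $(1-q)^{-a}=\sum_r\Sym^r(a)q^r$ turns sums into products, and $\Sym^r(\LL a)=\LL^r\Sym^r(a)$. Let $Y$ be locally closed in a smooth quasi-projective surface $W$, and let $\Hilb^n_Y(W)$ parametrize the subschemes supported in $Y$. G\"ottsche's formula \cite{Go,GLM} reads
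\begin{equation}\label{e:goettsche}
\sum_{n\ge0}[\Hilb^n_Y(W)]q^n=\prod_{l\ge1}(1-\LL^{l-1}q^l)^{-[Y]}.
\end{equation}
Its proof uses stratifications, bijective morphisms and the cell decomposition of the punctual Hilbert scheme, so it is valid in $\Mk$ for every $p$.

\subsubsection{}\label{n:h90} Two further rules follow from stratification and Hilbert's Theorem 90. If a finite abelian group $\Gamma$ of order prime to $p$ acts on $Y$, and acts on $\mathbb A^1$ by a character, then $[(Y\times\mathbb A^1)/\Gamma]=\LL[Y/\Gamma]$. If $\Gm^c$ acts on $Y$ with finite stabilizers, then $[Y]=(\LL-1)^c[Y/\Gm^c]$, the quotient being formed piecewise.

\subsection{Symmetric powers of sequences}

\begin{definition}
Let $\Theta\subset\Q$ be finite. A sequence $(P_d)_{d\ge1}$ in $\Z[x^{\pm1}]$ is \emph{$\Theta$-elementary} if, for some $b$ with $b\Theta\subset\Z$, it is given on each residue class modulo $b$, for large $d$, by a $\Q(x^{1/b})$-linear combination of the sequences $d^jx^{-\theta d}$ with $j\ge0$, $\theta\in\Theta$. A sequence in $\Mk$ has \emph{type $\Theta$} if it is a finite sum of sequences $cP_d(\LL)$, with $c\in\Mk$ and $(P_d)$ $\Theta$-elementary.
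\end{definition}

\begin{lemma}\label{l:type}
Let $(a_d)$ and $(a'_d)$ have types $\Theta$ and $\Theta'$. Then $(a_da_d')$ has type $\Theta+\Theta'$, the sequence $(\Sym^ra_d)$ has type $\Sigma^r\Theta$, and $\sum_{p\nmid d}a_dT^d$ has its poles in $\Theta$.
\end{lemma}

\begin{proof}
The first claim is clear. Since $\Sym^r(a+a')=\sum_i\Sym^i(a)\Sym^{r-i}(a')$, it reduces the second to the case $a_d=cP_d(\LL)$. Write $P_d=\sum_in_{d,i}x^i$. Let $G(q)=1+\sum_{j\geq1} c_jq^j$ have indeterminate coefficients, and write $\log G=\sum g_jq^j$. Then
\[
\prod_iG(x^iq)^{n_{d,i}}=\exp\Big(\sum_jg_jP_d(x^j)q^j\Big).
\]
Consider the coefficient of $q^r$ times a fixed monomial in the $c_j$. By the left side it lies in $\Z[x^{\pm1}]$. By the right side it is a fixed rational combination of products $\prod_iP_d(x^{j_i})$ with $\sum j_i=r$. Hence it is $\Sigma^r\Theta$-elementary. Substituting $x=\LL$ and $c_j=\Sym^jc$ in the left side gives $(1-q)^{-a_d}$, which proves the second claim.

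An elementary sequence stays elementary when its terms with $p\mid d$ are replaced by zero. Multiplying its generating series by a power of $\prod_\theta(1-x^{-b\theta}T^b)$ gives an element of $\Z[x^{\pm1}][T]$. This proves the last claim.
\end{proof}

\section{Motivic integration and Weil restriction}\label{s:tiles}

\subsection{Equivariant smooth models}

\subsubsection{} Fix a uniformizer $t$ and compatible roots $t^{1/M}\in\overline K$ for \emph{all} $M\geq1$. Let $v$ be the valuation of $\overline K$ with $v(t)=1$, and $\overline R$ its ring. Put $R(M)=R[t^{1/M}]$, $K(M)=K(t^{1/M})$ and $X(M)=X\otimes K(M)$.

The group scheme $\mu_M$ acts on $R(M)$ through the grading $\deg t^a=a\in\Q/\Z$, and $K(M)$ is a $\mu_M$-torsor over $K$. Actions on $R(M)$-schemes are assumed compatible with this one. On an affine scheme an action is a grading. We regard all these actions as actions of $\widehat\mu=\varprojlim\mu_M$, and we replace $M$ by a multiple whenever convenient. Let $\Gamma_d=\ker(\widehat\mu\to\mu_d)$. A function of degree $\delta$ is $\Gamma_d$-invariant exactly when $d\delta\in\Z$. Fixed loci and stabilizers are scheme-theoretic. Quotients by $\Gamma_d$ and by $\Gamma_d(k)$ have the same class in $\Mk$.

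\subsubsection{}\label{n:add} For $V$ smooth and proper over $K$, one has $\int_V|\omega|=\sum_C[C]\LL^{-\ord_C\omega}$, summed over the components of the special fibre of any formal weak N\'eron model \cite{LS,CNS}. We use this as follows. Suppose we are given finitely many smooth $R$-schemes $\cV_i$, \'etale maps $\cV_{i,K}\to V$, and locally closed sets $Y_i\subset\cV_{i,k}$ along which $\omega$ has order $a_i$. Suppose that the $\overline R$-points of $\bigsqcup\cV_i$ specializing into $\bigsqcup Y_i$ inject into $V(\overline K)$, and that the $R$-points among them cover $V(K)$. Then
\[
\int_V|\omega|=\sum_i[Y_i]\LL^{-a_i}.
\]
Indeed, we may stratify the $Y_i$ into smooth pieces and dilate along them without changing the sum. The generic fibres of the resulting formal schemes map to $V^{\rm rig}$ by injective \'etale maps, hence by open immersions. So they form a formal weak N\'eron model.

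\subsubsection{}\label{n:U} Let $\cU$ be a smooth quasi-projective $R(M)$-scheme with a $\mu_M$-action. Let $\omega$ be an invariant volume form on its generic fibre, such that $t^{-\nu}\omega$ generates $\omega_{\cU/R(M)}$. Let $d\mid M$. At a $\Gamma_d$-fixed point of $\cU_k$, choose \'etale coordinates $x_i$ that are homogeneous for $\Gamma_d$, of degrees $\delta_i$ modulo $\frac1d\Z$. The \emph{age} of the point is $\sum_i\{-d\delta_i\}$, where braces denote the fractional part.

The next lemma is the version for group schemes of a computation of Edixhoven \cite{Ed} and of Halle and Nicaise, presented in \cite[\S2]{Pa}.

\begin{lemma}\label{l:weil}
The $R(d)$-scheme $\cV=(\operatorname{Res}_{R(M)/R(d)}\cU)^{\Gamma_d}$ is smooth, and its generic fibre is the descent of $\cU_{K(M)}$ to $K(d)$. Over a component of $\cU_k^{\Gamma_d}$ of codimension $c$ and age $a$, the map $\cV_k\to\cU_k^{\Gamma_d}$ is a locally trivial $\mathbb A^c$-bundle, along which $\omega$ has order $d\nu+c-a$.
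\end{lemma}

\begin{proof}
The scheme $\cV$ represents equivariant sections, so the claim on the generic fibre is descent along a torsor. If $\cU$ is the affine space with coordinates $x_i$, the equivariant sections are $x_i=t^{\{d\delta_i\}/d}y_i$, and $\cV$ is the affine space with coordinates $y_i$. In general, the infinitesimal lifting criterion shows that the $y_i$ are \'etale coordinates on $\cV$, and that those with $d\delta_i\notin\Z$ trivialize $\cV_k\to\cU_k^{\Gamma_d}$. The order of $\omega$ is $d\nu+\sum\{d\delta_i\}=d\nu+c-a$.
\end{proof}

Thus a set $Y$ of fixed points of age $a$ contributes $[Y]\LL^{a-d\nu}$ to a sum as in \S\ref{n:add}.

\subsection{Tiles and blocks}

\begin{definition}
A \emph{tile of weight $\nu$} of $(X,\omega)$ is a pair $\tau=(\cU,Y)$. Here $\cU$ is as in \S\ref{n:U}, its generic fibre is an invariant open subscheme of $X(M)$, and $Y\subset\cU_k$ is locally closed and $\mu_M(k)$-stable. The \emph{points} of $\tau$ are the $\overline R$-points of $\cU$ specializing into $Y$. They form a Galois-stable subset of $X(\overline K)$.

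A \emph{tiling} is a family of tiles which partition $X(\overline K)$, such that for each $n$ only finitely many tiles contain a point of degree at most $n$ over $K$.
\end{definition}

For $d,m\ge1$, let $Y_a\subset Y$ be the set of $\Gamma_{dm}$-fixed points of age $a$, and put
\[
I_{d,m}(\tau)=\sum_a[Y_a/\Gamma_d]\,\LL^{a-dm\nu}.
\]
By Lemma \ref{l:weil} the exponents are integers, and $I_{d,m}(\tau)=0$ unless $\tau$ contains a $K(dm)$-point.

\begin{definition}
Let $\Delta\subset\mathbb R^c$ be the interior of a rational polytope, with $c\geq0$, and let $\nu$ be a rational affine function. A \emph{block} is a family of tiles $\tau_u=(\cU_u,Y)$ of weights $\nu(u)$, for $u\in\Delta\cap\Q^c$, such that:
\begin{itemize}
\item the pairs $(\cU_{u,k},Y)$ are all equal to one pair $(W,Y)$ with an action of some $\Gm^c\times\mu_N$, and $\Gm^c$ has finite stabilizers on $Y$;
\item a local function on $W$ of bidegree $(w,\delta)$ has degree $\delta-\langle w,u\rangle$ on $\cU_{u,k}$.
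\end{itemize}
The \emph{exponents} of the block are the values of $\nu$ at the vertices of $\overline\Delta$.
\end{definition}

\begin{lemma}\label{l:block}
For a block with set of exponents $\Theta$ and fixed $m$, the sequence $d\mapsto\sum_uI_{d,m}(\tau_u)$ has type $m\Theta$.
\end{lemma}

\begin{proof}
Put $z=dmu$. Identify the character group of $\Gamma_{dm}$ with $\Q/\Z$ through multiplication by $dm$. A function of bidegree $(w,\delta)$ then has character $dm\delta-\langle w,z\rangle$. So the sets $Y_a$ depend only on $d$ modulo $N$ and $z$ modulo $\Z^c$. As the stabilizers in $\Gm^c$ have bounded order, they are empty for all but finitely many classes of $z$. By \S\ref{n:h90},
\[
[Y_a/\Gamma_d]=(\LL-1)^c\,[Y_a/(\Gm^c\times\mu_{N/\gcd(N,d)})],
\]
which depends only on the same two classes.

Our sequence is therefore an $\Mk$-linear combination of sequences $\sum_z\LL^{a-dm\nu(z/dm)}$. Here $(z,d)$ runs through a coset of a lattice, inside the cone $z\in dm\Delta$. Triangulate this cone without adding rays, and write $x$ for $\LL$. The generating series becomes a rational function whose denominator has only factors $1-x^{-bm\theta}T^b$ with $\theta\in\Theta$. Its coefficients are thus $m\Theta$-elementary.
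\end{proof}

\section{Equivariant minimal models}\label{s:model}

In this section and the next, $X$ is as in the main theorem. By $(*)$ and \cite{Na}, wild inertia acts trivially on its cohomology. The letter $N$ will denote a multiple of $d_0$ whose prime-to-$p$ part $N'$ is so divisible that $\sigma^{N'}$ acts unipotently. We put $s=t^{1/N}$.

\subsection{Weights and the minimal model program}

\subsubsection{}\label{n:wt} Let $E$ be a component of the special fibre of a normal model $\cZ$ of $X(d)$, and normalize its valuation by $v_E(t)=1$. The \emph{weight} of $E$ is $v_E(\omega)$, where $\omega$ is viewed as a rational section of $\omega_{\cZ/R(d)}(\cZ_{k,\red}-\cZ_k)$; compare \cite{MN}. The divisors of least weight are called \emph{essential}. We use three standard facts.
\begin{enumerate}
\item[(a)] Suppose that $\cZ$ is proper and that all components of $\cZ_k$ have weight $\nu$. Then the log discrepancy for $(\cZ,\cZ_{k,\red})$ of a divisor of weight $\nu'$ is a positive multiple of $\nu'-\nu$.
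\item[(b)] Tame base change preserves weights, by the ramification formula.
\item[(c)] On a proper log smooth model the sheaf above is $\Omega^2_{\log}$. It commutes with every normalized base change, and the new model is log smooth. The essential divisors are the monomial divisors in the cones spanned by the components of least weight. Each is a component of a log blow-up.
\end{enumerate}
By $(*)$, (b) and (c), the least weight $\lambda$ is the same for $X$ and $X(N)$. Moreover, a divisor of $X(N)$ is essential if and only if it lies over an essential divisor of $X$.

\subsubsection{}\label{n:mmp} The surface $X$ has a projective sncd model, by Chow's lemma together with resolution, principalization and embedded resolution for excellent threefolds \cite{CP08,CP19,CJS}. Run the minimal model program with the reduced special fibre as boundary. It does not change $X$, and it ends with a projective $\Q$-factorial model $\cX$ such that $(\cX,\cX_{k,\red})$ is dlt and $K_\cX+\cX_{k,\red}$ is nef.

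For $p=0$ or $p>5$ this program is established in \cite{B+}. For a $\Q$-factorial dlt pair whose reduced boundary contains the special fibre, the cone theorem, the existence of flips and special termination hold for every $p$ \cite[\S4]{TY}. For $p>0$, contractions are obtained as in \cite{HW}; we recall the argument.

Let $L=K_\cX+\cX_{k,\red}+H$ be nef, with $H$ ample. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the special fibre of a normal model has connected punctured completions at its closed points. So the $S_2$-hull of $\cX_{k,\red}$ is universally homeomorphic to it. By adjunction this hull carries a semi log canonical pair, and abundance for such surfaces \cite{Ta} shows that $L|_{\cX_k}$ is semiample. Since $L$ is ample on $X$, it is semiample by Keel's theorem in the form \cite[Theorem 1.2]{Wi}.

\subsection{The construction of the model}

The following statement replaces the equivariant Kulikov models of \cite{HN18}, which need not exist.

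\begin{proposition}\label{p:model}
For sufficiently divisible $N$, the surface $X(N)$ has a projective model $\cY$ with a $\mu_N$-action such that:
\begin{enumerate}
\item $S=\cY_k$ is reduced, and $t^{-\lambda}\omega$ generates $\omega_{\cY/R(N)}$;
\item $\cY$ is log smooth outside finitely many rational double points of $S$;
\item the components of $S$ are normal and $\Q$-Cartier, and two distinct components which meet lie in different $\mu_N(k)$-orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step i. $\cX$ is log smooth at the generic points of its strata.} A nef vertical divisor is a multiple of the fibre, so all components of $\cX_k$ have the same weight. By (a) this weight is $\lambda$, and the essential divisors are the log canonical places. Their centres are the strata, and at the generic point $\eta$ of a stratum the pair has strict normal crossings.

Write $t=u\prod x_j^{N_j}$ at $\eta$, with $u$ a unit. Log smoothness fails exactly when $p>0$, every $N_j$ is divisible by $p$, and the residue of $u$ is a $p$-th power. In that case $t=\varphi^p(1+\varepsilon)$ with $\varepsilon\in\mathfrak m_\eta$. Take an essential divisor $E$ of $X(d_0)$ centred over $\eta$. As $p\nmid d_0$, we get $t^{1/d_0}=\varphi'^p(1+\varepsilon')$ with $v_E(\varepsilon')>0$. By the same criterion no model is log smooth along $E$, contradicting (c).

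\emph{Step ii. Base change.} Let $N$ be divisible by all the multiplicities of $\cX_k$, and let $\cY$ be the normalization of $\cX\otimes R(N)$. Over the log smooth locus of $\cX$ it is the saturated base change, which has a $\mu_N$-action and reduced special fibre. The complement has codimension at least two. Hence the grading extends to $\cO_\cY$, and $\cY_k$ is reduced. Its components are essential, which gives (1).

By \S\ref{n:wt}, the pair $(\cY,\cY_k)$ is log canonical, and the generic points of its log canonical centres lie over those of the strata of $\cX$. There $\cY$ is log smooth with simplicial cones, and the branches of $\cY_k$ lie over distinct components of $\cX_k$. At any other point of codimension one of $\cY_k$ the pair is plt, so $\cY_k$ is regular \cite[2.31]{Ko}. Thus $\cY$ is log smooth outside a finite set $\Xi$ of closed points, none of which is a log canonical centre.

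\emph{Step iii. The $S_2$-hull $S^+$ of $\cY_k$.} Let $S_i$ be the normalized components and $D_i\subset S_i$ their double curves. Then $K_{S_i}+D_i\sim0$. By adjunction \cite[4.8]{Ko}, divisors over $S_i$ centred above $\Xi$ have discrepancy $>-1$, hence $\ge0$. So above $\Xi$, either $S_i$ has at worst a rational double point not on $D_i$, or $S_i$ and $D_i$ are both smooth \cite[2.29]{Ko}.

Each branch of a double curve lies on two branches of $\cY_k$, and the punctured completions of $\cY_k$ are connected. Hence there is one branch in the first case, and there are exactly two in the second. So above $\Xi$ the surface $S^+$ is smooth, has a rational double point, or is formally $xy=0$.

\emph{Step iv. $S^+=\cY_k$.} We have $\omega_{S^+}\cong\cO_{S^+}$, so duality gives $\chi(\cO_{S^+})\le2$. On the other hand
\[
\chi(\cO_{S^+})=\chi(\cO_X)+\operatorname{length}(\cO_{S^+}/\cO_{\cY_k}).
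\]
This settles the K3 case.

In the other case $X(N)$ has a rational point, so it is an abelian surface. It has semi-abelian reduction by the choice of $N$. For any prime $l\neq p$, the identity component of the N\'eron model of its dual has a section of order $l$. The Poincar\'e biextension extends to the product of this identity component with the N\'eron model of $X(N)$ \cite[VIII, 7.1]{SGA7}. We obtain a $\mu_l$-torsor on the latter model, hence on the smooth locus of $\cY$, with geometrically connected generic fibre.

Simplicial toric singularities and rational double points have finite local class groups, and the punctured germ $xy=0$ is simply connected. So for large $l$ the torsor extends over $\cY\setminus\Xi$, and its restriction to $\cY_k\setminus\Xi$ extends over $S^+$. This cover is connected, by the connectedness theorems of Zariski and Grothendieck applied to the normalization of $\cY$ in the torsor. Its dualizing sheaf is trivial, so $l\chi(\cO_{S^+})\le2$. Since $\chi(\cO_X)=0$, the length is again zero.

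\emph{Step v. The double curves.} At a point of $\Xi$ with two branches, $\cY$ is now formally $xy=s^a\varphi(z)$, with $\varphi\in R(N)[[z]]$ not divisible by $s$. The branch $x=s=0$ is locally the support of the pull-back of a component of $\cX_k$, so it is $\Q$-Cartier. If $\varphi$ were not a unit, this branch would meet the surface $y=\varphi=0$ in a single point, which is impossible. Hence $\cY$ is log smooth there, proving (2). At every point the branches of $S$ lie over distinct components of $\cX_k$, which gives (3).
\end{proof}

\begin{lemma}\label{l:toric}
The points of $X(\overline K)$ specializing to the log smooth locus of $\cY$ are partitioned by finitely many blocks whose only exponent is $\lambda$.
\end{lemma}

\begin{proof}
Consider an orbit of open strata of codimension $c$ in the log smooth part of $S$. By (3), the vertical Cartier divisors near one stratum spread out to invariant divisors near the orbit. Their fractional ideals are graded. So we can cut the orbit into finitely many smooth invariant pieces $V$, near each of which there are homogeneous rational functions $\xi_1,\dots,\xi_c$ that form with $s$ a basis of the vertical Cartier divisors.

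These functions give a smooth map to a toric scheme. On points specializing to $V$, the vector $(v(\xi_i))_i$ ranges over the rational points $u$ of an open simplex. Adjoin the $(\xi_i/t^{u_i})^{\pm1}$. The resulting model $\cU_u$ is smooth, and its special fibre is the product of $\Gm^c$ with a neighbourhood of $V$ in the orbit of strata. Its canonical sheaf is the pull-back of $\Omega^2_{\log}$, so it is generated by $t^{-\lambda}\omega$. The tiles $(\cU_u,V\times\Gm^c)$ form the required block.
\end{proof}

\section{Rational double points}\label{s:rdp}

\subsection{Simultaneous resolution and monodromy}

\subsubsection{}\label{n:E} Write $H^2(X)=H^2(X_{\overline K},\Q_\ell)$; we omit Tate twists. Let $\cE$ be the set of $\theta\in\Q$ whose order $b$ in $\Q/\Z$ is prime to $p$, and such that the $b$-th cyclotomic polynomial divides the characteristic polynomial of $\sigma$ on $H^2(X)$. It is a finite union of cosets of $\Z$.

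An element $\theta\in\frac1{N'}\Z$ defines a character of $\mu_N(k)$. Suppose that this character occurs in $\Pi\otimes k$, where $\Pi$ is a lattice with a $\mu_N(k)$-action and $\Pi\otimes\Q_\ell$ is a subquotient of $H^2(X)$. Then $\theta\in\cE$. Indeed, $\mu_N(k)$ has order prime to $p$, so eigenvalues lift to characteristic zero, where the representation is rational.

\subsubsection{} A \emph{germ of weight $\nu$} consists of the following data:
\begin{itemize}
\item an affine flat $R(N)$-scheme $\cY$ of finite type with a $\mu_N$-action, whose generic fibre is an invariant open subscheme of $X(N)$;
\item the $\mu_N(k)$-orbit of a rational double point $P\in\cY_k$, at which $t^{-\nu}\omega$ generates $\omega_{\cY/R(N)}$.
\end{itemize}
Let $A=A_P$ be the henselian local ring at $P$. Let $G_p$ be the $p$-part of $\mu_N$ (trivial if $p=0$), and let $G'$ be the stabilizer of $P$ in $\mu_{N'}$. The group $G=G'\times G_p$ acts on $A$.

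The descent argument in the next lemma is in the spirit of \cite{LM,CLL}; see also \cite{Kou}.

\begin{lemma}\label{l:res}
There is a projective simultaneous resolution $\cZ\to\Spec A$ over $R(N)$ on which $G_p$ acts. The sum of the $\Cl(A_P)\otimes\Q_\ell$ over the orbit is a Galois-equivariant quotient of $H^2(X)$.
\end{lemma}

\begin{proof}
By \cite{Ar74}, a deformation of a rational double point has a simultaneous resolution after a finite base change. Choose one over an extension $L\supset K(N)$ which is normal over $K(N')$, and let $E$ be its exceptional fibre. The singularity is rational, so line bundles on the resolution are classified by their degrees on the components of $E$. Their group $\Pi$ is also the Picard group of the generic fibre
\[
A\otimes_{R(N)}L=A^{G_p}\otimes_{R(N')}L.
\]
By smooth and proper base change, $H^2(A\otimes\overline K,\Q_\ell)=H^2(E,\Q_\ell)=\Pi\otimes\Q_\ell$.

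Compactify $\cY$ to a proper model of $X(N)$, and resolve it over $L$ along the orbit. Nearby cycles give maps
\[
\bigoplus H^2_E\longrightarrow H^2(X)\longrightarrow\bigoplus H^2(E,\Q_\ell),
\]
where $H^2_E$ is cohomology of the special fibre with supports in $E$. The composite is the intersection matrix, which is invertible. So the second map is onto. It is the restriction map on geometric generic fibres, so it is equivariant.

The finite group $\Aut(L/K(N'))$ therefore acts unipotently, hence trivially, on $\Pi$. Take an ample class in $\Pi$. Its norm is a line bundle on $A^{G_p}[1/t]$ whose pull-back is a positive multiple of that class. It is represented by a $G_p$-graded divisorial ideal $\mathfrak a\subset A$. Put $\cZ=\operatorname{Proj}\bigoplus_j\mathfrak a^{(j)}$. This construction commutes with flat base change, and over $L$ it gives back the chosen small resolution. So $\cZ$ is a simultaneous resolution, and $\Cl(A)=\Pic\cZ=\Pi$.
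\end{proof}

\subsubsection{} Put $\widetilde S=\cZ_k$. Let $r\geq1$ be the largest integer such that every exceptional curve $C\subset\widetilde S$ lifts to a flat divisor modulo $s^r$. Since $H^0(\cO_C(C))=0$, the relative Hilbert scheme is unramified at $C$. So the lifts are unique, and they are invariant under the connected group $G_p$. In particular the maximal ideal of $A$ is graded. The number $r$ is finite, because the generic fibre is affine.

Let $V_j$ be the punctured spectrum of $A/s^j$, and put $\Lambda=\ker(\Cl(A)\to\Cl(A/s))$. Under $\Cl(A)=\Pic\widetilde S$, the lattice $\Lambda$ is spanned by the exceptional curves.

\begin{lemma}\label{l:period}
The number $r$ is the largest integer such that every element of $\Lambda$ is trivial on $V_r$. Moreover $\nu+r/N\in\cE$.
\end{lemma}

\begin{proof}
The lifted curves trivialize the generators of $\Lambda$ on $V_r$. As $A/s^r$ has depth two, units on $V_r$ lift to $V_{r+1}$. Restriction to $V_{r+1}$ thus defines a homomorphism
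\[
\pi\colon\Lambda\longrightarrow\ker(\Pic V_{r+1}\to\Pic V_r)=H^1(V_1,\cO)\cdot s^r.
\]
Its definition does not involve $\cZ$, so it is $G'$-equivariant.

The obstruction to lifting the canonical section of $\cO(C)$ one step further lies in $H^1(\widetilde S,\cO(C))s^r=H^1(C,\cO_C(C))s^r\cong k$. Up to sign, $\pi(C)$ is its restriction to $V_1$. This restriction map is injective, because $H^1_E(\cO(C))$ is dual to $H^1(\widetilde S,\cO(-C))=0$. By the maximality of $r$ we get $\pi\ne0$, which proves the first claim.

The image of $H^1(\widetilde S,\cO(C))$ is a submodule of length one in $H^1(V_1,\cO)=H^2_{\mathfrak m}(A/s)$. It is therefore the socle, for every $C$. By local duality the socle is dual to the generator $t^{-\nu}\omega$, so it has degree $\nu$. Thus $\pi$ takes its values in a line of degree $\theta=\nu+r/N$.

The lifted curves have $G_p$-homogeneous local equations, so the obstruction cocycles are $G_p$-invariant. Hence $\theta$ is trivial on $G_p$, that is, $\theta\in\frac1{N'}\Z$. The character $\theta|_{G'}$ is a quotient of $\Lambda\otimes k$. By Frobenius reciprocity, $\theta$ occurs in the sum of these spaces over the orbit. Now apply Lemma \ref{l:res} and \S\ref{n:E}.
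\end{proof}

\subsection{A normal form}

The next statement is a quantitative and equivariant form of the relation between equisingularity and weights familiar from \cite{Wa}.

\begin{proposition}\label{p:normal}
One can write $\widehat A=R(N)[[x_1,x_2,x_3]]/(F)$, with $G$-homogeneous $x_i$ and $F=\sum c_mx^m$, in such a way that the following hold for some positive weights $w_i\in\frac12\Z$ and $h=w_1+w_2+w_3-1$.
\begin{enumerate}
\item Modulo $s$, $F$ is the sum of a polynomial $f_0$ of weight $h$ and terms of higher weight. The only singularity of the cone $f_0=0$ is a rational double point, and $h-w_i\ge1$ for all $i$.
\item For all $m$ one has $\ord_s(c_m)\ge r(h-\langle w,m\rangle)$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof for type $\mathsf A_l$]
Choose homogeneous generators and a homogeneous equation. The polar form of its quadratic part is homogeneous of rank at least two, so we may assume it nondegenerate in $x_1,x_2$. The successive substitutions in the Morse lemma with parameters can be taken homogeneous. They give $F=Q(x_1,x_2)-\varphi(x_3)$, where either $Q=x_1x_2$, or $p\ne2$ and $Q=x_1^2-x_2^2$. In both cases $Q=y_1y_2$ with $G_p$-homogeneous linear forms $y_i$. Up to a unit $\varphi=\prod_{i=0}^l(x_3-a_i)$, and the $a_i\in\overline K$ are distinct because $X$ is smooth.

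The divisors $y_1=x_3-a_i=0$ have distinct classes in $\Pi=\Z^{l+1}/\Z(1,\dots,1)$. The Galois group of $K(N')$ acts trivially on $\Pi$, so it fixes each of them. Hence $a_i\in R(N)$, and $x_3-a_i$ is $G_p$-homogeneous.

The lattice $\Lambda$ is generated by the differences of these divisors. On the cover $\{y_1\ne0\}$, $\{y_2\ne0\}$ their transition functions are $(x_3-a_i)/(x_3-a_j)$. Since $1/x_3$ is nonzero in $H^1(V_1,\cO)$, Lemma \ref{l:period} gives $r=\min_{i\ne j}\ord_s(a_i-a_j)$.

The group $G'$ permutes the $x_3-a_i$ up to the character of $x_3$. Averaging gives a homogeneous element $x_3-a$ with $\ord_s(a-a_i)\geq r$ for all $i$, and we take it as the new $x_3$. The proposition holds with $w=(1,l,1)$ if $Q=x_1x_2$, and with $w=(\frac{l+1}2,\frac{l+1}2,1)$ otherwise.
\end{proof}

\begin{proof}[Proof for types $\mathsf D$ and $\mathsf E$]
We work over $\widehat A$. Let $C$ be the trivalent exceptional curve, and let the three chains attached to it have $e_i-1$ curves. Contract the chains by the line bundle of degree $1$ on $C$ and $0$ on the other curves. We obtain $\cZ\to\cZ'$ with $H^1(\cO_{\cZ'})=0$, and $S'=\cZ'_k$ is the corresponding contraction of $\widetilde S$. Let $\cJ_j\subset\cO_{S'}$ be the ideal of functions vanishing to order at least $j$ along $C$.

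At a singular point of $S'$, write the chain as $C=C_0,C_1,\dots,C_{e-1}$. Let $C_e$ be a curve germ transversal to $C_{e-1}$ at a general point. The completed local ring is $k[[\alpha,\beta,\gamma]]/(\alpha\beta-\gamma^e)$, with
\[
\operatorname{div}\alpha=\sum_{i<e}(e-i)C_i,\qquad\operatorname{div}\gamma=\sum_{i\le e}C_i.
\]
There $\cJ_j$ is generated by the $\alpha^a\gamma^b$ with $ea+b\ge j$.

\emph{Step i. The graded ring.} The sheaf $\cJ_j/\cJ_{j+1}$ is a line bundle on $C\cong\mathbb P^1$ of degree $-j+\sum_i\lfloor j/e_i\rfloor$. This is at least $-1$, because $\sum1/e_i>1$. By formal functions, $H^1(\cJ_j)=0$ for all $j\geq0$.

Hence the graded ring of $A/s$ for $\ord_C$ is the section ring of the $\Q$-divisor $\sum P_i/e_i-P_0$ on $\mathbb P^1$, with $P_1,P_2,P_3$ distinct. It depends only on the Dynkin type. In each characteristic, each type is represented by a quasi-homogeneous singularity \cite{Ar77}, and for that singularity $\ord_C$ is given by the grading \cite{De}. So the graded ring is $k[x_1,x_2,x_3]/(f_0)$, a rational double point of the same type. The data $(w;h)$ are $(2,l-2,l-1;2l-2)$ for $\mathsf D_l$, and $(3,4,6;12)$, $(4,6,9;18)$, $(6,10,15;30)$ for $\mathsf E_6$, $\mathsf E_7$, $\mathsf E_8$.

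The group $G$ preserves the filtration, so we may choose $G$-homogeneous generators $\bar x_i$ of the graded ring. Any lifts of them to $\widehat A$ give a presentation satisfying (1).

\emph{Step ii. Lifting the generators.} At the generic point of $C$, write the ideal of its lift as $(\xi,s^r)$. For $0<\rho\le r$, let $v_\rho$ be the monomial valuation with $v_\rho(s)=1$ and $v_\rho(\xi)=\rho$. Let $\cI_c\subset\cO_{\cZ'}$ be the ideal defined by $v_r\ge c$. It is $G_p$-invariant. We claim that
\begin{equation}\label{e:IJ}
0\to\cI_{c-1}\xrightarrow{\ s\ }\cI_c\to\cJ_{\lceil c/r\rceil}\to0
\end{equation}
is exact for $c\geq1$. Only surjectivity at the singular points of $S'$ needs proof. For this it suffices to lift $\alpha$ and $\gamma$ to functions with $v_r\ge er$ and $v_r\ge r$ respectively.

Work over the completion of $\cZ'$ at such a point, and put $D_i=C_0+\dots+C_i$ for $i<e$. Here $C_0$ is affine, and $D_i\cdot C_i=-1$ for $i\geq1$. So $H^1(\cO(D_i))=0$ by induction. The canonical section of $\cO(D_i)$ is defined modulo $s^r$ by the lifted curves. It therefore extends to a section $p_i$ of the lifted line bundle, and $v_r(p_i)\ge r$. Likewise $H^1(\cO(C_e))=0$, so the canonical section of $\cO(C_e)$ lifts to a section $p'$. The products $p_0\cdots p_{e-1}$ and $p_{e-1}p'$ are sections of trivial bundles, and they are the required lifts.

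From \eqref{e:IJ} and induction we get $H^1(\cI_c)=0$ for all $c\geq0$. So \eqref{e:IJ} is exact on global sections, and the $\bar x_i$ have $G_p$-homogeneous lifts $x_i$ with $v_r(x_i)\ge rw_i$.

\emph{Step iii. Any such lifts satisfy (2).} Otherwise, let $\rho<r$ be the minimum of $\ord_s(c_m)/(h-\langle w,m\rangle)$ over the monomials of weight less than $h$. The graded ring of $v_\rho$ is $k(C)[s,\xi]$. Since $x_i\in(\xi,s^r)^{w_i}$ and $\rho<r$, the initial form of $x_i$ is $\bar x_i\in k(C)\xi^{w_i}$. Take the part of degree $\rho h$ in the equation $F(x)=0$. The coefficient of some positive power of $s$ is a nonzero relation of weight less than $h$ among the $\bar x_i$. This is impossible.

\emph{Step iv. Equivariance for $G'$.} Let $g\in G'$, and write $g(x_i)=\varphi_i(x)$. We can choose the series $\varphi_i$ so that modulo $s$ it is $\chi_i(g)x_i$ plus terms of higher weight, where $\chi_i$ is the character of $\bar x_i$. Give $s$ the value $1$ and $x_j$ the value $\rho w_j$. Let $\rho\le r$ be maximal such that every $\varphi_i$ has value $\rho w_i$.

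Suppose $\rho<r$. After setting $s=1$, the initial forms of the $\varphi_i$ are
\[
\psi_i=\chi_i(g)x_i+(\text{terms of lower weight}),
\]
and the lower terms are not all zero. They define a triangular automorphism $\psi$ of $\mathbb A^3$. Let $F^g$ be obtained by applying $g$ to the coefficients of $F$. By Step iii, both $F$ and $F^g$ have initial form $f_0$. Since $F$ divides $F^g(\varphi)$, we find that $f_0$ divides $f_0(\psi)$. So $\psi$ is an automorphism of the cone $f_0=0$. It fixes the singular point and preserves the valuation of the trivalent curve, which is given by the grading. As $w_i<h$, the lower terms must vanish, a contradiction.

Hence $\rho=r$, and $v_r(gx_i)\ge rw_i$ for all $g$. Replace $x_i$ by $|G'|^{-1}\sum_g\chi_i(g)^{-1}gx_i$, and apply Step iii again.
\end{proof}

\subsection{Tiling a germ}

\begin{proposition}\label{p:germ}
The points specializing to a germ of weight $\nu$ are partitioned by finitely many blocks with exponents in $\cE\cup\{\nu\}$.
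\end{proposition}

\begin{proof}
Proposition \ref{p:normal} is unaffected by changing the $x_i$ modulo a high power of the maximal ideal. So we may take them to be $\mu_N$-homogeneous functions on $\cY$. Shrink $\cY$ so that their common zeros in $\cY_k$ form the orbit of $P$.

Put $\rho_0=r/N$. For rational $0<\rho\le\rho_0$, let $\cY_\rho$ be obtained by adjoining the $x_i/t^{\rho w_i}$ over a suitable $R(M)$. Its $t$-adic completion has one piece for each point of the orbit, given in the closed unit polydisc by
\[
F_\rho=t^{-\rho h}F(t^{\rho w_1}x_1,t^{\rho w_2}x_2,t^{\rho w_3}x_3)=0.
\]
This series has integral coefficients by (2). The form $t^{-\nu}\omega$ is a unit times $dx_1dx_2dx_3/dF$, and $\sum w_i-h=1$. So $t^{-\nu-\rho}\omega$ generates the dualizing sheaf of $\cY_\rho$.

For $\rho<\rho_0$ the reduction of $F_\rho$ is $f_0$. The smooth locus of $\cY_\rho$, with its whole special fibre, is a tile. Its points are those with $\min_iv(x_i)/w_i=\rho$. These tiles form a block with exponents $\nu$ and $\nu+\rho_0$: we take $u=\rho/2$, and let $\Gm$ act on the punctured cones with weights $2w$.

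The remaining points are the $\overline R$-points of $\cY_{\rho_0}$. The reduction of $F_{\rho_0}$ is $f_0$ plus terms of lower weight. Scaling exhibits this surface as a deformation of the cone and moves every point towards the vertex. So it has only rational double points. The smooth locus of $\cY_{\rho_0}$ is a single tile of weight $\nu+\rho_0$, which lies in $\cE$ by Lemma \ref{l:period}. Each orbit of singular points is a germ of that weight, and we repeat the construction there.

It remains to see that the process stops. Since $X$ is smooth, some $t^c$ lies in the Jacobian ideal $(F,\partial F)$. As $h-w_i\ge1$, we get $t^{c}\in t^{\rho_0}(F_{\rho_0},\partial F_{\rho_0})$. By induction, all germs that occur have weight less than $\nu+c$. Along a chain of germs the weights increase strictly within the discrete set $\cE$. So only finitely many germs occur.
\end{proof}

In Lemma \ref{l:toric} and Proposition \ref{p:germ}, the parameter $u$ of a point is bounded, and is determined by the valuations of finitely many fixed functions. It thus takes finitely many values on points of bounded degree. We have proved:

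\begin{proposition}\label{p:tiling}
The surface $X$ has a tiling made of finitely many blocks, with exponents in $\cE\cup\{\lambda\}$.
\end{proposition}

\section{Hilbert schemes of points on a surface}\label{s:hilb}

\subsection{The volume form}

\subsubsection{} The form $\bigwedge_i\mathrm{pr}_i^*\omega$ on $X^n$ descends to the locus of reduced subschemes. In every characteristic it extends to a volume form $\omega^{[n]}$ on $\Hilb^n(X)$. It is enough to check this in codimension one, where two points collide. There the ideal is \'etale locally $(x^2-ax+b,\,y-cx-e)$, and $da\,db\,dc\,de=\pm dx_1dy_1dx_2dy_2$.

In the same way, for a tile $(\cU,Y)$ of weight $\nu$, the scheme $\Hilb^n(\cU/R(M))$ is smooth and its canonical sheaf is generated by $t^{-n\nu}\omega^{[n]}$.

\subsection{Motivic integral}

The following formula was proved in \cite[\S6]{Pa} for $p=0$, and modulo $q^p$ for sncd models with multiplicities prime to $p$.

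\begin{theorem}\label{t:formula}
Given a tiling of $X$, put $I_{d,m}=\sum_\tau I_{d,m}(\tau)$. For every $d\ge1$ we have, in $\Mk[[q]]$,
\[
\sum_{n\ge0}q^n\int_{\Hilb^n(X(d))}|\omega^{[n]}|=\prod_{m\ge1}\left(1-\LL^{m-1}q^m\right)^{-I_{d,m}}.
\]
\end{theorem}

\begin{proof}
\emph{Step i. Uniform tiles.} Call a tile $(\cU,Y)$ \emph{uniform} if all points of $\cU_k$ have the same stabilizer in $\widehat\mu$. We refine the tiling into uniform tiles without changing the $I_{d,m}$.

Fixed loci of diagonalizable groups on smooth varieties are smooth. After cutting $Y$ into finitely many pieces and shrinking $\cU$, we may assume the following. The scheme $\cU$ is affine, $Y$ lies in a fixed locus $V=\cU_k^H$, every point of $V$ has stabilizer $H$, and $V$ is cut out by homogeneous functions $\xi_1,\dots,\xi_c$ with independent differentials.

Choose rational numbers $b_i>0$ representing $\deg\xi_i$. For rational $u\in\prod(0,b_i]$, adjoin the $\xi_i/t^{u_i}$, and invert those with $u_i<b_i$. We get a smooth model whose special fibre is the product of $V$ with copies of $\Gm$ and $\mathbb A^1$. The coordinates on the copies of $\mathbb A^1$ are invariant. So the preimage of $Y$ defines a uniform tile $\tau_u$ of weight $\nu+\sum u_i$. Its points are those of $\tau$ with $\min(v(\xi_i),b_i)=u_i$ for all $i$. Hence we obtain a tiling again.

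Put $D=dm$. Unless $\Gamma_D\subset H$, both $I_{d,m}(\tau)$ and all the $I_{d,m}(\tau_u)$ vanish. If $\Gamma_D\subset H$, the age along $Y$ is $\sum\{-Db_i\}$. The tile $\tau_u$ contributes only if all the $D(b_i-u_i)$ are integers. In that case, by \S\ref{n:h90},
\[
I_{d,m}(\tau_u)=[Y/\Gamma_d]\,\LL^{-D\nu}\prod_i\epsilon_i\LL^{-Du_i},
\]
where $\epsilon_i=\LL$ if $u_i=b_i$, and $\epsilon_i=\LL-1$ otherwise. The sum over $u_i$ telescopes to $\LL^{\{-Db_i\}}$. Thus $\sum_uI_{d,m}(\tau_u)=I_{d,m}(\tau)$.

\emph{Step ii. One uniform tile.} The group $\Gamma_d$ acts on $\cU_k$ through a free action of a quotient $\mu_j$, so $W=\cU_k/\Gamma_d$ is a smooth surface. Take a subscheme of $X(d)$ of length $n$ supported in the tile. Its closure in $\cU$ is finite and flat, and gives an equivariant section of $\Hilb^n(\cU/R(M))$. We apply Lemma \ref{l:weil} to this smooth scheme.

By flat descent, $\Hilb^n(\cU_k)^{\Gamma_d}$ is $\Hilb^a(W)$ if $n=ja$, and is empty if $j\nmid n$. Let $Z$ be the preimage of a subscheme $\bar Z\subset W$ of length $a$. The tangent space at $Z$ is $\operatorname{Hom}(I_{\bar Z},\cO_Z)$, and $\cO_Z$ is a sum of $j$ free $\cO_{\bar Z}$-modules of rank one, one for each character of $\mu_j$. So each character has multiplicity $2a$, and the age is $a(j-1)$. By \eqref{e:goettsche}, the generating series of the contributions is
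\[
\sum_a[\Hilb^a_{Y/\Gamma_d}(W)]\left(\LL^{j-1-dj\nu}q^j\right)^a=\prod_{m:\ j\mid m}\left(1-\LL^{m-1}q^m\right)^{-[Y/\Gamma_d]\LL^{-dm\nu}}.
\]
The group $\Gamma_{dm}$ acts trivially on $\cU_k$ if $j\mid m$, and has no fixed points otherwise. So the right side is $\prod_m(1-\LL^{m-1}q^m)^{-I_{d,m}(\tau)}$.

\emph{Step iii. All tiles.} A subscheme of $X(d)$ of length $n$ is uniquely a disjoint union of subschemes supported in single tiles. For given $n$ and $d$, only finitely many tiles can occur. For each distribution of the lengths, take the product of the models of Step ii. Remove the closure of the locus of its generic fibre where two supports meet. As the tiles are disjoint, this does not affect the relevant part of the special fibre. Taking the union of subschemes then defines an \'etale map to $\Hilb^n(X(d))$, and the hypotheses of \S\ref{n:add} hold. So the total series is the product of the series of the tiles.
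\end{proof}

\section{Proof of the conjecture}\label{s:proof}

\subsection{The least weight}

Over $\mathbb C((t))$, the next statement was proved by Hodge theory in \cite{HN18}.

\begin{proposition}\label{p:lambda}
We have $\lambda\in\cE$.
\end{proposition}

\begin{proof}
Let $\cY$ be as in Proposition \ref{p:model}. Suppose first that $X$ is a torsor under an abelian surface $J$. Then $H^*(X)=H^*(J)$, so $J$ is tame. The smooth locus of $\cY$ maps to the N\'eron model of $X(N)\cong J(N)$. The components of that model thus have weight at most $\lambda$, hence equal to $\lambda$. This means that $-\lambda$ is congruent modulo $\Z$ to the base change conductor $c(J)$. By \cite[Theorem 8.6]{HN11}, the cyclotomic polynomial attached to the order of $c(J)$ in $\Q/\Z$ divides the characteristic polynomial of $\sigma$ on $H^2(J)$. That order is prime to $p$ by tameness, so $\lambda\in\cE$.

Now let $X$ be a K3 surface, and let $S_1,\dots,S_b$ be the components of $S$. The line $H^2(S,\cO_S)$ is dual to $t^{-\lambda}\omega$, so it has degree $\lambda$.

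We first compute the kernel of $H^2(S,\Q_\ell)\to H^2(X)$. The nearby cycles satisfy $R^0\Psi=\Q_\ell$ and $R^1\Psi=\coker(\Q_\ell\to\bigoplus\Q_{\ell,S_i})$. This holds by \cite{Na} on the log smooth locus, and by simultaneous resolution at the double points. Since $H^1(S)\subset H^1(X)=0$, the space $H^0(R^1\Psi)$ has dimension $b-1$, and it surjects onto our kernel. The classes of the $S_i$ lie in the kernel. By Zariski's lemma, their images in $\bigoplus H^2(S_i)$ span a space of dimension $b-1$. It follows that $H^2(S)$ injects into $H^2(X)$ if $b=1$, and that in all cases
\[
H'=\ker\Big(H^2(S)\to\bigoplus H^2(S_i)\Big)
\]
injects into $H^2(X)$.

\emph{Case 1: $b=1$.} The minimal resolution $\widetilde S$ is a K3 surface, and $G_p$ acts on it by Lemma \ref{l:res}. K3 surfaces have no vector fields \cite{RS}, so this action is trivial and $\lambda\in\frac1{N'}\Z$.

Let $W$ be the Witt ring of $k$, and $H=H^2_{\rm crys}(\widetilde S/W)$. If $p=0$, take $W=k$ and de Rham cohomology. Let $\Lambda_0\subset H$ be spanned by the exceptional curves. The equivariant surjection $H\to H^2(\widetilde S,\cO)$ kills $\Lambda_0$. So the character $\lambda$ is a composition factor of the torsion of $H/\Lambda_0$, or of the reduction of its free quotient.

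The free quotient has the same integer-valued character as $H^2(S,\Q_\ell)$, by \cite{KM}. So in the second case $\lambda\in\cE$. The torsion embeds in $\Lambda_0^\vee/\Lambda_0=\bigoplus_P\Cl(A_P/s)\otimes W$, which is an equivariant quotient of $\bigoplus_P\Cl(A_P)\otimes W$. So in the first case Lemma \ref{l:res} and \S\ref{n:E} apply.

If $b>1$, we argue as in Kulikov's classification. On the minimal resolution of $S_i$, the reduced preimage of the double curve is a nonzero nodal anticanonical divisor. By adjunction there are two possibilities. Either the surface is rational, and the divisor is a cycle of rational curves or a smooth curve of genus one. Or it is ruled over a curve of genus one, and the divisor consists of two disjoint sections or of one smooth bisection.

\emph{Case 2: $b>1$, without triple points.} The number of rational components is $\chi(\cO_S)=2$. So $S$ is a chain with rational ends, and each other component meets its neighbours in two sections. If $D_j$ are the double curves, then
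\[
E=\coker\Big(\prod\Pic^0S_i\to\prod\Pic^0D_j\Big)
\]
is an elliptic curve on which $\mu_N$ acts by group automorphisms. By Mayer--Vietoris, $\operatorname{Lie}E=H^2(S,\cO_S)$ and $V_\ell E=H'$. The connected group $G_p$ acts trivially on $E$. An automorphism of $E$ of order $a$ prime to $p$ acts on $\operatorname{Lie}E$ by a primitive $a$-th root of unity, and all primitive $a$-th roots are eigenvalues on $V_\ell E$. Hence $\lambda\in\cE$.

\emph{Case 3: there is a triple point.} By connectedness, all the $S_i$ are rational and their double curves form cycles. So the dual complex is a closed connected surface, and $H'$ is its second cohomology group. By the residue theorem on the double curves, the residues of $t^{-\lambda}\omega$ at the triple points form a nonzero $2$-cycle with coefficients in $k$. It has degree $-\lambda$.

The ideals of the triple points are $G_p$-graded, so $G_p$ acts trivially on this cycle. A generator of $\mu_N(k)$ multiplies it by $\pm1$. Hence either $\lambda\in\Z$, or $p\neq2$ and $\lambda\in\frac12+\Z$. In the first case $\lambda\in\cE$, since an ample class is invariant. In the second, the dual complex is orientable and the generator reverses its orientation. So $-1$ is an eigenvalue on $H'$.
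\end{proof}

\subsection{Poles of the zeta function}

\begin{proof}[Proof of the main theorem]
Let $\Theta$ be the set of exponents of the tiling in Proposition \ref{p:tiling}. By Proposition \ref{p:lambda} we have $\Theta\subset\cE$, which is (1). By Lemma \ref{l:block}, the sequence $(I_{d,m})_d$ has type $m\Theta\subset\Sigma^m\Theta$. Theorem \ref{t:formula} gives
\[
\int_{\Hilb^n(X(d))}|\omega^{[n]}|=\sum_{\sum m\alpha_m=n}\ \prod_m\LL^{(m-1)\alpha_m}\Sym^{\alpha_m}(I_{d,m}).
\]
By Lemma \ref{l:type} this sequence has type $\Sigma^n\Theta$, and (2) follows.

If $\theta\in\Sigma^n\Theta$, then $e^{2\pi i\theta}$ is an eigenvalue of $\sigma$ on $\Sym^nH^2(X)$. As the degree is even, this tame representation is contained in $H^{2n}(\Sym^nX_{\overline K},\Q_\ell)$. The variety $\Sym^nX$ satisfies Poincar\'e duality with $\Q_\ell$-coefficients, and the Hilbert--Chow morphism is proper and birational. So pull-back to $\Hilb^n(X)$ is injective, and $e^{2\pi i\theta}$ is a monodromy eigenvalue of $\Hilb^n(X)$.
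\end{proof}

\subsection{Further remarks}

\subsubsection{} Most elements of $\Sigma^n\Theta$ can fail to be poles. Let $K=\mathbb C((t))$, and let $X$ be the quartic
\[
w^2(x^2+y^2+z^2)+x^4+y^4+z^4+tw^4=0
\]
of \cite{HN18}. Let $\omega$ generate the relative dualizing sheaf of this model. The special fibre has a single node; let $\widetilde S$ be its minimal resolution.

\begin{proposition}\label{p:quartic}
For this surface, $Z_{\Hilb^n(X),\omega^{[n]}}(T)$ equals
\[
\frac{[\Hilb^n\widetilde S]\,T}{1-T}+\sum_{1\le j\le\sqrt n}(-1)^j\,[\Hilb^{n-j^2}\widetilde S]\,\frac{\big(\LL^{j(j+1)/2}+\LL^{j(j-1)/2}\big)\,T}{1-\LL^{-j^2}T^2}.
\]
Its poles are exactly the numbers $j^2/2$ with $0\le j\le\sqrt n$.
\end{proposition}

\begin{proof}
Rescaling $x,y,z$ by $t^\rho$ gives a tiling with three kinds of tiles:
\begin{itemize}
\item the smooth locus of the special fibre, of class $[\widetilde S]-\LL-1$ and weight $0$;
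\item for $0<\rho<\frac12$, a punctured quadratic cone of class $\LL^2-1$ and weight $\rho$, whose coordinates have degree $-\rho$;
\item the quadric $x^2+y^2+z^2=-1$, of class $\LL^2+\LL$ and weight $\frac12$, on which $\mu_2$ acts freely with quotient of class $\LL^2$.
\end{itemize}
Summing, we find $I_{d,m}=[\widetilde S]$ for $d$ even. For $d$ odd,
\[
I_{d,m}=[\widetilde S]-\begin{cases}(\LL+1)\LL^{-(dm-1)/2}&m\text{ odd},\\ \LL^{1-dm/2}&m\text{ even}.\end{cases}
\]
Put formally $u=\LL^{1-d/2}q$. For $d$ odd, the series of Theorem \ref{t:formula} is then $\sum_n[\Hilb^n\widetilde S]q^n$ multiplied by
\[
\prod_{m\text{ even}}(1-u^m)\prod_{m\text{ odd}}(1-\LL^{1/2}u^m)(1-\LL^{-1/2}u^m)=\sum_{j\in\Z}(-1)^j\LL^{j/2}u^{j^2},
\]
where we used Jacobi's triple product identity. Summing over $d$ gives the formula. Each numerator has nonzero Poincar\'e polynomial, so each candidate is a pole.
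\end{proof}

\subsubsection{} In particular $Z_{X,\omega}$ has the poles $0$ and $\frac12$, but $\frac12+\frac12$ is not a pole for $\Hilb^2(X)$. This corrects the computation sketched at the end of the arXiv version of \cite{Pa}, which finds three poles in that case.

\end{document}
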